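\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\les}{\lesssim}
\newcommand{\NN}{\mathbf N}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\Av}{\mathcal A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global solutions for quadratic dispersive systems]{Global solutions to 3D quadratic dispersive systems with general space-time resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence and scattering for 3D semilinear quadratic systems with radial dispersion relations. No assumption is made on the space-time resonances away from zero and infinite frequency. The data belong to unweighted $L^1$-based Besov spaces and need no symmetry. For fractional Schr\"odinger systems of order $1<\alpha<2$, every quadratic interaction is allowed, including $u\bar u$, and the result holds in the scaling-critical space $\dot B^{3-\alpha}_{1,\infty}$. We also treat Schr\"odinger systems with arbitrary masses under a null condition at zero frequency, and Klein--Gordon systems with different speeds. The proof combines the $L^p$-improving property of circular means with a decomposition of the profile by spatial scale. The same estimates solve the final data problem.
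\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns small solutions of the quadratic dispersive system
\begin{equation}\label{sys}
\begin{cases}
(\partial_t+i\omega_j(D))u_j=\displaystyle\sum_{k,l=1}^n B_{jkl}(u_k,u_l),\qquad 1\le j\le n,\\
u_j(0)=u_{0,j}.
\end{cases}
\end{equation}
Here $u_j:\R\times\R^3\to\C$, $D=\sqrt{-\Delta}$, the functions $\omega_j:(0,\infty)\to\R$ are smooth, and
\[
\mathcal F B_{jkl}(u,v)(\xi)=\int_{\R^3}m_{jkl}(\xi,\eta)\,\hat u(\eta)\hat v(\xi-\eta)\,d\eta .
\]
Complex conjugates are included by adding $\bar u_j$ to the unknowns, with dispersion relation $-\omega_j$. The basic example is
\begin{equation}\label{model}
(\partial_t+iD^\alpha)u=u\bar u .
\end{equation}

In three dimensions the quadratic power is the Strauss exponent \cite{St}, so the linear decay estimates just fail to give global existence. The usual remedy is to analyze the phase
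\[
\phi_{jkl}(\xi,\eta)=\omega_j(|\xi|)-\omega_k(|\eta|)-\omega_l(|\xi-\eta|)
\]
and the sets $\mathcal R=\{\phi_{jkl}=0\}$ and $\mathcal T=\{\nabla_\eta\phi_{jkl}=0\}$. This is the space-time resonance method of Germain--Masmoudi--Shatah \cite{GMS} and Gustafson--Nakanishi--Tsai \cite{GNT}. It requires weighted data, and the argument has to be adapted to the geometry of $\mathcal R\cap\mathcal T$.

For the Schr\"odinger equation, global existence for the nonlinearities $u^2$ and $\bar u^2$ can be found in \cite{HMN,GMS}, and almost global existence for $u\bar u$ in \cite{GH}. Wang \cite{W} obtained global solutions when $u\bar u$ carries a factor vanishing at zero frequency, and Su \cite{Su} treated systems. Guo--Liu--Song \cite{GLS} proved global existence for \eqref{model} with $1<\alpha<2$ and no such factor, for data with two weights. Their paper, which also discusses the general system \eqref{sys}, is our starting point. For Klein--Gordon systems with different speeds, $\mathcal R\cap\mathcal T$ can contain spheres. These were handled under a separation condition by Germain \cite{G}, under a non-degeneracy condition by Ionescu--Pausader \cite{IP}, and with rotation vector fields by Deng \cite{D}. The last two works allow quasilinear terms. See \cite{BG} for the second iterate in the case of generic resonances.

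Two other approaches should be mentioned. Generalized Strichartz estimates \cite{GN,GLNW} are insensitive to the shape of $\mathcal R\cap\mathcal T$, but require radial symmetry or angular regularity about a fixed point. Bejenaru--Borges--Chan \cite{BBC} recently used trilinear restriction theory to treat the Schr\"odinger equation with $u^2$ and $\bar u^2$ in unweighted Sobolev spaces. No theorem for Sobolev data can hold for the whole class \eqref{sys}, or even for \eqref{model} with $3/2<\alpha<2$; see Remark \ref{rem:sharp}.

Our aim is one theorem for \eqref{sys} that needs neither weights, nor angular regularity, nor information about $\mathcal R\cap\mathcal T$. Informally it reads as follows. The precise statement is Theorem \ref{thm:main}.

\begin{theorem}\label{thm:rough}
Suppose that $\omega_j'$ never vanishes and that $\omega_j''$ vanishes only to finite order. Suppose that the system obeys explicit size conditions as the frequencies tend to $0$ or $\infty$. Then data that are small in a corresponding $L^1$-based Besov space give global solutions of \eqref{sys}, and these solutions scatter.
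\end{theorem}

For example, the size condition on the symbols is void if they are supported where $|\xi|$, $|\eta|$ and $|\xi-\eta|$ lie in a compact subset of $(0,\infty)$. Thus for this class of dispersion relations, resonances at finite non-zero frequency never obstruct small data scattering, however degenerate they are and however they feed into one another.

We give two applications. Write $\|f\|_{\dot B^s_{1,\infty}}=\sup_N N^s\|P_Nf\|_{L^1}$, where $P_N$ is the Littlewood--Paley projection.

\begin{theorem}\label{thm:frac}
Let $\omega_j(\rho)=c_j\rho^\alpha+b_j$ with $c_j\in\R\setminus\{0\}$ and $b_j\in\R$. Assume one of the following.
\begin{enumerate}
\item[(i)] $1<\alpha<2$, and the $m_{jkl}$ are Coifman--Meyer symbols.
\item[(ii)] $2\le\alpha<3$, and the $m_{jkl}$ are Coifman--Meyer symbols, multiplied when $c_k+c_l=0$ by $|\xi|^\mu(|\xi|^2+|\eta|^2)^{-\mu/2}$ for some $\mu>\alpha-2$.
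\end{enumerate}
If $\varepsilon=\|u_0\|_{\dot B^{3-\alpha}_{1,\infty}}$ is small, then \eqref{sys} has a global solution, unique in the class of Theorem \ref{thm:main}. There are $u_j^\pm$ and $\delta'>0$ such that, for all dyadic $N$ and $\pm t\ge0$,
\[
N^{\frac32-\alpha}\big\|P_N\big(u_j(t)-e^{-it\omega_j(D)}u_j^\pm\big)\big\|_{L^2}\les\varepsilon^2\jb{tN^\alpha}^{-\delta'} .
\]
In case \textup{(i)}, if $u_0$ is small in $W^{\ell,1}$ for some $\ell\ge2$, then $u\in C(\R;H^s)$ and $u$ scatters in $H^s$ for $0\le s<\ell-\frac32$.
\end{theorem}

The space $\dot B^{3-\alpha}_{1,\infty}$ is invariant under translations and under the scaling of \eqref{model}. It contains the data of \cite{GLS}. It allows the spatial decay $|x|^{-\alpha}$, which is optimal for \eqref{model}, whereas the norm in \cite{GLS} requires decay faster than $|x|^{-1-\alpha/2}$. The theorem includes the case $c_j=2^{1-\alpha}$, $c_k=c_l=1$, $b_j=b_k+b_l$, in which $\mathcal R\cap\mathcal T$ contains the three-dimensional set $\{\xi=2\eta\}$.

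\begin{theorem}\label{thm:KG}
Let $c_j,b_j>0$, and assume that $c_k^2/b_k\ne c_l^2/b_l$ whenever $(c_k,b_k)\neq(c_l,b_l)$. Let $\ell\geq2$ and let $a_{jkl}$ be constants. Then the system
\[
(\partial_t^2-c_j^2\Delta+b_j^2)v_j=\sum_{k,l}a_{jkl}v_kv_l
\]
has a global solution for all small data in $W^{\ell+1,1}\times W^{\ell,1}$. The solution scatters in $H^{s+1}\times H^s$ for $0\le s<\ell-\frac32$.
\end{theorem}

The results are semilinear. They do not give the integrable pointwise decay obtained in \cite{GLS} for weighted data. Equation \eqref{model} with $\alpha=2$ lies exactly on the boundary of our size condition and is not covered.

We now outline the proof, which has three ingredients.

\begin{itemize}
\item In bipolar coordinates in $\R^3$, the measure $\int\delta_0(\phi-\sigma)\,d\eta$ is bounded on dyadic regions, whether or not $\nabla_\eta\phi$ vanishes. Hence the iteration for $\|\hat u\|_{L^\infty}$ closes on each interval $t\sim T$ up to a factor $\log T$. What is missing is a small negative power of $T$.
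\item We replace $L^\infty_\xi$ by a norm that is $L^r$ in the radius and $L^p$ in the angle, with $1\ll r\ll p<\infty$. The estimate survives, because each level set of $\phi$ is a union of circles, and circular means on the sphere double the Lebesgue exponent. With finite exponents we can interpolate with $L^2$.
\item We split the profile into pieces of spatial radius $S$ with arbitrary centers, and give each piece the weight $S^\delta$. An interaction at time $T$ creates a piece of radius about $T$, unless an input is already larger. If both inputs have $S\ge T^{8/15}$, their weights more than pay for it. Otherwise one input decays like $T^{-4/3}$, apart from a thin set of frequencies. This gives a gain in $L^2$, and interpolation transfers the gain to our norm.
\end{itemize}

The decomposition by frequency and spatial scale, combined with a Lebesgue norm of the Fourier transform, is inspired by the norms of \cite{IP}. Writing a solution as a superposition of modulated free waves is the usual transference principle, used in Fourier--Lebesgue spaces by Gr\"unrock \cite{Gr}. The rectangle argument in Lemma \ref{lem:sub} is due to Carbery--Christ--Wright \cite{CCW}.

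\section{Assumptions and resolution spaces}

We write $A\les B$ if $A\le CB$, and $\jb{x}=(1+|x|^2)^{1/2}$. The letters $N,N_i,L$ denote elements of $2^{\mathbb Z}$, and $\delta_0$ is the Dirac mass. Fix an even $\varphi\in C_0^\infty((-2,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Fix $\psi\in C_0^\infty((\frac12,2))$ with $\sum_N\psi(\rho/N)=1$ for $\rho>0$. Set
\[
\psi_N(\xi)=\psi(|\xi|/N),\qquad \widehat{P_Nf}=\psi_N\hat f,\qquad A_N=\{N/2\le|\xi|\le2N\}.
\]
For a bounded interval $I$ of positive length, put
\[
q(I)=\frac{|I|}{\sup_{\tau\in I}|\tau|}\in(0,2].
\]

\subsection{Assumptions}
Fix $\alpha>0$ and $K\geq1$. Let $\lambda$ be one of the two functions
\[
\lambda(\rho)=1\qquad\text{or}\qquad\lambda(\rho)=\rho+\rho^{-1}.
\]
The first choice is for scale-invariant problems. The second allows polynomial degeneration at $0$ and $\infty$.

\medskip
\noindent\textbf{(H1)} For all $j$, all $\rho,\epsilon>0$, all $N$ and all integers $\nu\ge1$,
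\begin{gather*}
|\omega_j'(\rho)|\gtrsim\rho^{\alpha-1}\lambda(\rho)^{-K},\qquad
|\omega_j^{(\nu)}(\rho)|\les_\nu\rho^{\alpha-\nu}\lambda(\rho)^K,\\
\big|\{\rho\in[N,2N]:|\omega_j''(\rho)|\le\epsilon N^{\alpha-2}\}\big|\les N\lambda(N)^K\epsilon^{1/K}.
\end{gather*}

A triple $\NN=(N_1,N_2,N_3)$ is \emph{admissible} if there are $\xi\in A_{N_1}$ and $\eta\in A_{N_2}$ with $\xi-\eta\in A_{N_3}$. Its two largest entries are then comparable. For such a triple we write
\[
N=\max_iN_i,\qquad L=\min_iN_i,\qquad \Lambda=\lambda(N)\frac NL .
\]
We use the variables $(\rho_1,\rho_2,\rho_3)=(|\xi|,|\eta|,|\xi-\eta|)$, and denote by $\Omega(\NN)$ the set of $(\xi,\eta)$ with $N_i/4<\rho_i<4N_i$ for $i=1,2,3$.

\medskip
\noindent\textbf{(H2)} There are numbers $M_{jkl}(\NN)\ge0$ such that, for all $\beta$,
\[
|\partial^\beta_{\xi,\eta}m_{jkl}|\les_\beta M_{jkl}(\NN)L^{-|\beta|}\quad\text{on }\Omega(\NN).
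\]

Let $J_{jkl}(\NN)$ be the smallest closed interval containing $\phi_{jkl}(\Omega(\NN))$, and let
\begin{equation}\label{defM}
\MM_{kl}(\NN)=\sup_{\rho_1,\sigma}\iint\frac{\rho_2\rho_3}{\rho_1}\,\delta_0\big(\omega_k(\rho_2)+\omega_l(\rho_3)-\sigma\big)\,d\rho_2\,d\rho_3 .
\end{equation}
Here $\rho_i\in(N_i/4,4N_i)$ are restricted to be the sides of a triangle. The integral is finite because $\omega_k'\ne0$.

\medskip
\noindent\textbf{(H3)} There are positive weights $w_j(N)$ and $\gamma>0$ such that, for all $j,k,l$ and all admissible $\NN$,
\[
M_{jkl}(\NN)\,\MM_{kl}(\NN)\,q(J_{jkl}(\NN))^{1/4}\,\frac{w_k(N_2)w_l(N_3)}{w_j(N_1)}\les\Lambda^{-\gamma}.
\]

Condition (H3) is no restriction on any finite set of triples. The factor $q^{1/4}$ is bounded and can be ignored when convenient. It is small for strongly non-resonant interactions, where it takes the place of a normal form.

\subsection{Resolution spaces}
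The parameter $r\ge100$ will be chosen large, depending on $\alpha,K,\gamma$. Put
\begin{equation}\label{param}
p=100Kr,\qquad \delta=\frac1{16pr}.
\end{equation}
For exponents $r_1,p_1$ define the dilation-invariant norm
\[
\|f\|_{\LL^{r_1,p_1}}=\Big(\int_0^\infty\|f(\rho\,\cdot)\|_{L^{p_1}(S^2)}^{r_1}\frac{d\rho}\rho\Big)^{1/r_1}.
\]
For functions supported in one annulus $A_N$, these norms increase with $r_1$ and $p_1$, up to constants. For such a function and $S\ge1$, let
\[
\|f\|_{E_{N,S}}=\sum_{|\beta|\le4}(N/S)^{|\beta|}\|\partial^\beta f\|_{\LL^{r,p}} .
\]
This norm describes a function localized at scale $S/N$ in physical space. The space $Y_N$ is defined by
\[
\|f\|_{Y_N}=\inf\Big\{\sum_i S_i^\delta\|f_i\|_{E_{N,S_i}}:\ f=\sum_ie^{-ix_i\cdot\xi}f_i,\ \operatorname{supp}f_i\subset A_N,\ x_i\in\R^3,\ S_i\ge1\Big\}.
\]
It is a Banach space, and
\begin{equation}\label{Yemb}
N^{-3}\|f\|_{L^1}+N^{-3/2}\|f\|_{L^2}\les\|f\|_{\LL^{r,p}}\le\|f\|_{Y_N}.
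\end{equation}

For a positive measure $\nu$ on $\R$, let
\[
\|\nu\|_*=\sup_I q(I)^{-1/2}\nu(I).
\]
Then $\nu(\R)\le\sqrt2\|\nu\|_*$ and $\|\delta_0\|_*\le1$. Let $\mm=\delta_0+d\tau$. The space $X_N$ consists of the functions
\begin{equation}\label{defX}
a(t)=\int_\R e^{it\tau}f(\tau)\,d\mm(\tau),\qquad t\ge0,\quad f\in L^1(\mm;Y_N),
\end{equation}
for which the measure $\nu_f=\|f(\tau)\|_{Y_N}\,d\mm(\tau)$ satisfies $\|\nu_f\|_*<\infty$. The norm $\|a\|_{X_N}$ is the infimum of $\|\nu_f\|_*$ over all representations \eqref{defX}. This is a Banach space of continuous $Y_N$-valued functions, and $\sup_t\|a(t)\|_{Y_N}\le\sqrt2\|a\|_{X_N}$. A constant function $f$ satisfies $\|f\|_{X_N}\le\|f\|_{Y_N}$. Finally, for $\C^n$-valued functions,
\[
\|f\|_Y=\sup_{j,N}\frac{\|\psi_Nf_j\|_{Y_N}}{w_j(N)},\qquad
\|a\|_X=\sup_{j,N}\frac{\|\psi_Na_j\|_{X_N}}{w_j(N)} .
\]

\begin{lemma}\label{lem:data}
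We have $\|\hat u_0\|_Y\les\sup_{j,N}w_j(N)^{-1}\|P_Nu_{0,j}\|_{L^1}$.
\end{lemma}

\begin{proof}
Take $\tilde\psi\in C_0^\infty((\frac12,2))$ equal to $1$ on $\operatorname{supp}\psi$. Then
\[
\psi_N\hat u_{0,j}=c\int P_Nu_{0,j}(x)\,e^{-ix\cdot\xi}\tilde\psi(|\xi|/N)\,dx .
\]
The map $x\mapsto e^{-ix\cdot\xi}\tilde\psi(|\xi|/N)$ is continuous into $Y_N$ and bounded uniformly in $x$ and $N$.
\end{proof}

In terms of the profiles $a_j(t,\xi)=e^{it\omega_j(|\xi|)}\hat u_j(t,\xi)$, the system \eqref{sys} becomes
\begin{equation}\label{inteq}
a=\hat u_0+\DD(a,a),
\end{equation}
where
\begin{align}
\psi_{N_1}\DD_j(a,b)&=\sum_{k,l}\sum_{N_2,N_3}\DD^{\NN}_{jkl}(\psi_{N_2}a_k,\psi_{N_3}b_l),\label{series}\\
\DD^\NN_{jkl}(a,b)(t,\xi)&=\psi_{N_1}(\xi)\int_0^t\!\!\int_{\R^3}e^{is\phi_{jkl}}m_{jkl}(\xi,\eta)\,a(s,\eta)\,b(s,\xi-\eta)\,d\eta\,ds .\notag
\end{align}

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)}, and let $r$ be large enough. For $a,b\in X$, the series \eqref{series} converges absolutely in $X_{N_1}$. There is $\varepsilon_0>0$ such that, if $\varepsilon=\|\hat u_0\|_Y\le\varepsilon_0$, then \eqref{inteq} has a unique solution with $\|a\|_X\le2\varepsilon_0$. It satisfies $\|a\|_X\le2\varepsilon$ and is a Lipschitz function of $\hat u_0\in Y$. Moreover, there is $f^+\in Y$ such that
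\begin{equation}\label{scat}
\|\psi_N(a_j(t)-f_j^+)\|_{Y_N}\les\varepsilon^2w_j(N)\jb{tN^\alpha}^{-\delta/20}
\end{equation}
for all $j$, $N$ and $t\geq0$. In particular, this holds if $\sup_{j,N}w_j(N)^{-1}\|P_Nu_{0,j}\|_{L^1}$ is small.
\end{theorem}

\begin{remark}
The hypotheses are invariant under time reversal, so the same statement holds for $t\le0$. For rough data, \eqref{series} is the definition of the Duhamel term. Suppose that the symbols are bounded, and that either $\sum_{j,N}N^3w_j(N)$ or $\sum_{j,N}N^{3/2}w_j(N)$ is finite. Then by \eqref{Yemb} the convolutions converge absolutely, and $u$ is a mild solution in the ordinary sense.
\end{remark}

\begin{remark}
With $\lambda=\rho+\rho^{-1}$, condition (H1) holds for every algebraic function that is analytic on $(0,\infty)$, is not affine, and has no critical point there. This follows from the Puiseux expansions at $0$ and $\infty$. Examples are $\sqrt{b^2+c^2\rho^2}$ and $\rho\sqrt{2+\rho^2}$. So are the gravity-capillary relation $\sqrt{\rho+\rho^3}$ and the ion-acoustic relation $\rho\sqrt{(2+\rho^2)/(1+\rho^2)}$, both of which have inflection points. The wave equation is excluded.
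\end{remark}

\begin{remark}\label{rem:sharp}
Consider \eqref{model} with $1<\alpha<2$ and $u_0=\varepsilon\jb{x}^{-\kappa}$, $\varepsilon>0$. If $\kappa\ge\alpha$, then $\|P_Nu_0\|_{L^1}\les\varepsilon\min(N^{\alpha-3},N^{-4})$. This weight satisfies (H3) by Section \ref{sec:proof}, so there is a bounded global solution for small $\varepsilon$.

If $0<\kappa<\alpha$, no global solution is bounded on every finite time interval, whatever $\varepsilon$ is. This follows from the test function method, as in \cite{II}. Let $\zeta$ be the multiple of $\jb{x/R}^{-4}$ with integral one, so that $|D^\alpha\zeta|\les R^{-\alpha}\zeta$. Then $y(t)=\operatorname{Re}\int u\zeta\,dx$ satisfies $y'\ge\frac12y^2-CR^{-2\alpha}$ and $y(0)\gtrsim\varepsilon R^{-\kappa}$. For large $R$ it blows up in finite time. When $\frac32<\kappa<\alpha$, these data belong to every $H^s$.
\end{remark}

\section{Linear and bilinear estimates}\label{sec:lin}

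In Sections \ref{sec:lin}--\ref{sec:duh} we fix $j,k,l$ and an admissible triple $\NN$. We omit the indices, and write $\omega_1,\omega_2,\omega_3$ for $\omega_j,\omega_k,\omega_l$.

Rescale frequencies by $N$ and time by $N^{-\alpha}$, so that $\omega_i$ is replaced by $N^{-\alpha}\omega_i(N\cdot)$. This preserves the norms of $Y_{N_i}$ and $X_{N_i}$ and the number $q(J)$. It divides both $\DD^\NN$ and $\MM$ by $N^{3-\alpha}$. We keep the original value of $\Lambda$. We may therefore assume that $N=1$ and $\Lambda^{-1}\le N_i\le1$, and that on $[N_i/8,8N_i]$
\begin{equation}\label{norm1}
|\omega_i'|\gtrsim\Lambda^{-C},\qquad|\omega_i^{(\nu)}|\les\Lambda^C\quad(1\le\nu\le20),\qquad
\big|\{|\omega_i''|\le\epsilon\}\big|\les\Lambda^C\epsilon^{1/K}.
\end{equation}
\emph{The letter $C$ in an exponent of $\Lambda$ denotes a number that depends only on $\alpha$ and $K$, and not on $r$.} Implicit constants may depend on $r$. We also have
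\begin{equation}\label{norm2}
|J|\les\Lambda^C,\qquad \Lambda^{-C}\les\MM\les\Lambda^C .
\end{equation}
Only the lower bound needs comment. For fixed $\xi$, bipolar coordinates give
\begin{equation}\label{bipolar}
d\eta=\frac{\rho_2\rho_3}{\rho_1}\,d\rho_2\,d\rho_3\,d\vartheta,
\end{equation}
where $\vartheta\in[0,2\pi)$ is the azimuth of $\eta$ about $\xi$. Hence each section $\{\eta:(\xi,\eta)\in\Omega(\NN)\}$ has volume at most $2\pi|J|\MM$. By admissibility, one of these sections contains a ball of radius $L/8$.

For $0<\theta<\pi$ and $z\in S^2$, let $\Av_\theta F(z)$ be the mean of $F$ over the circle at angle $\theta$ from $z$.

\begin{lemma}\label{lem:circ}
For $S\ge1$,
\begin{align}
\|\Av_\theta F\|_{L^p(S^2)}&\les(\sin\theta)^{-2/p}\|F\|_{L^{p/2}(S^2)},\label{circ1}\\
\|\Av_\theta|F|\|_{L^\infty(S^2)}&\les(S/\sin\theta)^{1/p}\big(\|F\|_{L^p(S^2)}+S^{-1}\|\nabla F\|_{L^p(S^2)}\big).\label{circ2}
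\end{align}
\end{lemma}

\begin{proof}
On spherical harmonics of degree $\ell$, the operator $\Av_\theta$ is multiplication by the Legendre polynomial of degree $\ell$ at $\cos\theta$. For $\ell\ge1$ this is $O((\ell\sin\theta)^{-1/2})$ by \cite[Theorem 7.3.3]{Sz}. Since $H^{1/2}(S^2)\subset L^4(S^2)$, we get $\|\Av_\theta\|_{L^2\to L^4}\les(\sin\theta)^{-1/2}$. Interpolation with $\|\Av_\theta\|_{L^\infty\to L^\infty}=1$ gives \eqref{circ1}.

For \eqref{circ2} we may assume $\theta\le\pi/2$, after replacing $z$ by $-z$. Let $H=|F|^p$. In polar coordinates about $z$,
\[
H(\theta,\vartheta)\les\int_\theta^{3\pi/4}(H+|\nabla H|)(\theta',\vartheta)\,d\theta',
\]
and $\sin\theta\les\sin\theta'$ on the range of integration. Integrating in $\vartheta$ gives
\[
\sin\theta\,\Av_\theta H(z)\les\|F\|_p^p+\|F\|_p^{p-1}\|\nabla F\|_p\les S\big(\|F\|_p+S^{-1}\|\nabla F\|_p\big)^p .
\]
Finally, $\Av_\theta|F|\le(\Av_\theta H)^{1/p}$.
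\end{proof}

These bounds deteriorate when the three frequencies are nearly collinear. The next lemma shows that such configurations occupy a small part of every level set of $\phi$. Let $\triangle$ be the set of $\rho=(\rho_1,\rho_2,\rho_3)\in\prod_i[N_i/2,2N_i]$ with
\[
d(\rho):=\min(\rho_2+\rho_3-\rho_1,\ \rho_3+\rho_1-\rho_2,\ \rho_1+\rho_2-\rho_3)\ge0 .
\]
We regard $\phi=\omega_1(\rho_1)-\omega_2(\rho_2)-\omega_3(\rho_3)$ as a function on $\triangle$.

\begin{lemma}\label{lem:sub}
For all $\sigma\in\R$ and $\epsilon>0$,
\[
\int_{\triangle\cap\{d\le\epsilon\}}\delta_0(\phi-\sigma)\,d\rho\les\Lambda^C\epsilon^{1/(8K)} .
\]
Consequently $\int_\triangle d(\rho)^{-6r/p}\delta_0(\phi-\sigma)\,d\rho\les\Lambda^C$.
\end{lemma}

\begin{proof}
The integral over all of $\triangle$ is $O(\Lambda^C)$, so we may assume $\epsilon\le L$. The conditions \eqref{norm1} are symmetric in the three indices and unchanged by signs. It is therefore enough to treat the region $0\le\rho_2+\rho_3-\rho_1\le\epsilon$. Put
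\[
G(x,y)=\omega_1(x+y)-\omega_2(x)-\omega_3(y)-\sigma,\qquad\text{so that}\qquad\partial_x\partial_yG=\omega_1''(x+y).
\]
After integrating in $\rho_1$, it remains to bound the area of a set $E$ on which
\[
x\in[N_2/2,2N_2],\quad y\in[N_3/2,2N_3],\quad x+y\in[N_1/2,3N_1],\quad|G(x,y)|\les\Lambda^C\epsilon .
\]

Let $\epsilon_1=\epsilon^{1/6}$. The part of $E$ where $|\omega_1''(x+y)|\le\epsilon_1$ has area $O(\Lambda^C\epsilon_1^{1/K})$. Cover the rest of $E$ by $O(s^{-2})$ squares $Q$ of side $s=c\Lambda^{-C}\epsilon_1$, on each of which $\partial_x\partial_yG$ has constant sign and modulus at least $\epsilon_1/2$. Suppose that the four corners of an axis-parallel rectangle lie in $E\cap Q$. Integrating $\partial_x\partial_yG$ over the rectangle shows that its area is $O(\Lambda^C\epsilon/\epsilon_1)$. Thus the sections $E_x=\{y:(x,y)\in E\cap Q\}$ satisfy
\[
|E_x\cap E_{x'}|\les\min\Big(s,\frac{\Lambda^C\epsilon}{\epsilon_1|x-x'|}\Big)\les\Lambda^C\Big(\frac{s\epsilon}{\epsilon_1|x-x'|}\Big)^{1/2}.
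\]
By the Cauchy--Schwarz inequality in $y$,
\[
|E\cap Q|^2\le s\iint|E_x\cap E_{x'}|\,dx\,dx'\les\Lambda^Cs^3(\epsilon/\epsilon_1)^{1/2}.
\]
The sum of $|E\cap Q|$ over the squares is $O(\Lambda^Cs^{-1/2}(\epsilon/\epsilon_1)^{1/4})=O(\Lambda^C\epsilon^{1/8})$. This proves the first claim. The second follows by dyadic summation, since $6r/p<1/(16K)$.
\end{proof}

\begin{lemma}\label{lem:disp}
Let $0<\epsilon\le1$, $S\geq1$ and $0<t\le2S^2$. If $f$ is supported in $A_{N_2}\cap\{|\omega_2''(|\xi|)|\ge\epsilon\}$, then
\[
\sup_x\Big|\int e^{i(x\cdot\xi-t\omega_2(|\xi|))}f(\xi)\,d\xi\Big|\les\Lambda^C\big(\epsilon^{-2}S^3t^{-3}\big)^{1-1/r}\|f\|_{E_{N_2,S}} .
\]
\end{lemma}

\begin{proof}
Let $y(\xi)=S^{-1}\big(x-t\omega_2'(|\xi|)\xi/|\xi|\big)$. The exponential is unchanged by the operator $\jb{y}^{-2}(1-iS^{-1}y\cdot\nabla_\xi)$. Since $t\le2S^2$, we have $S^{-|\beta|}|\partial^\beta y|\les\Lambda^C$ for $1\le|\beta|\le4$. After four integrations by parts and H\"older's inequality, the integral is bounded by a constant times
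\[
\Lambda^C\int\jb{y}^{-4}\sum_{|\beta|\le4}S^{-|\beta|}|\partial^\beta f|\,d\xi\les\Lambda^C\Big(\int_{\operatorname{supp}f}\jb{y}^{-4}d\xi\Big)^{1-1/r}\|f\|_{E_{N_2,S}} .
\]
On $\operatorname{supp}f$ the Jacobian of $\xi\mapsto y$ has modulus
\[
(t/S)^3|\omega_2''|\,(\omega_2'/|\xi|)^2\gtrsim\Lambda^{-C}\epsilon(t/S)^3 .
\]
The value of $y$ determines $\xi/|\xi|$ and $\omega_2'(|\xi|)$, because $\omega_2'$ has constant sign. Two distinct radii at which $\omega_2'$ takes the same value and $|\omega_2''|\geq\epsilon$ are at distance $\gtrsim\Lambda^{-C}\epsilon$, by Rolle's theorem and the bound on $\omega_2'''$. Hence the map has multiplicity $O(\Lambda^C/\epsilon)$ on $\operatorname{supp}f$. The change of variables gives $\int_{\operatorname{supp}f}\jb{y}^{-4}d\xi\les\Lambda^C\epsilon^{-2}(S/t)^3$.
\end{proof}

We call a smooth symbol $m$ \emph{normalized} if it is supported in $\Omega(\NN)\cap\{\xi\in A_{N_1}\}$ and
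\[
|m|\les1,\qquad|\partial^\beta m|\les\Lambda^C\quad(|\beta|\le8).
\]
For a normalized $m$, a function $\chi\in C_0^\infty(\R)$, $T\ge1$ and $\sigma\in\R$, define
\begin{equation}\label{defR}
R(f,g)(\xi)=\int_\R\int_{\R^3}\chi(t/T)e^{it(\phi(\xi,\eta)-\sigma)}m(\xi,\eta)f(\eta)g(\xi-\eta)\,d\eta\,dt .
\end{equation}
Here $f$ and $g$ are always supported in $A_{N_2}$ and $A_{N_3}$ respectively. Only finitely many functions $\chi$ will be used. We write $f^y(\eta)=e^{iy\cdot\eta}f(\eta)$ and
\[
h(\sigma)=\big(1+\operatorname{dist}(\sigma,J)/|J|\big)^{-1}.
\]

\begin{lemma}\label{lem:base}
Uniformly in $T\ge1$, $S\ge1$, $\sigma\in\R$ and $y\in\R^3$,
\begin{align}
\|R(f^y,g)\|_{\LL^{r,p}}&\les h(\sigma)\MM\Lambda^{C/r}\|f\|_{\LL^{r/2,p}}\|g\|_{\LL^{r/2,p}},\label{base1}\\
\|R(f^y,g)\|_{\LL^{2r,\infty}}&\les\Lambda^CS^{1/p}\|f\|_{E_{N_2,S}}\|g\|_{\LL^{r,\infty}}.\label{base2}
\end{align}
\end{lemma}

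\begin{proof}
For fixed $\rho_1$, consider the measure
\[
d\kappa=1_\triangle\,\frac{\rho_2\rho_3}{\rho_1}\,T\jb{T(\phi-\sigma)}^{-2}\,d\rho_2\,d\rho_3 .
\]
We decompose it along the level sets $\phi=\sigma'$ with $\sigma'\in J$, and use
\[
\int_JT\jb{T(\sigma'-\sigma)}^{-2}d\sigma'\les h(\sigma).
\]
By \eqref{defM}, \eqref{norm1} and Lemma \ref{lem:sub}, for $F\geq0$ and $i=2,3$ we get
\[
\int d\kappa\les h\MM,\qquad\int F(\rho_i)\,d\kappa\les h\Lambda^C\|F\|_{L^1},\qquad\iint d(\rho)^{-6r/p}d\kappa\,\frac{d\rho_1}{\rho_1}\les h\Lambda^C .
\]
Here and below, radial norms are taken with respect to $d\rho/\rho$. Apply H\"older's inequality in $d\kappa$ with exponents $2r$, $r/2$, $r/2$ and $(1-\frac9{2r})^{-1}$, and then use $\MM\gtrsim\Lambda^{-C}$. This gives
\begin{equation}\label{radial}
\Big\|\int d(\rho)^{-3/p}F(\rho_2)G(\rho_3)\,d\kappa\Big\|_{L^{2r}_{\rho_1}}\les h\MM\Lambda^{C/r}\|F\|_{L^{r/2}}\|G\|_{L^{r/2}} .
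\end{equation}

Let $\theta_2$ and $\theta_3$ be the angles that $\eta$ and $\xi-\eta$ make with $\xi$. They depend only on $\rho$. By Heron's formula, the triangle with sides $\rho_1,\rho_2,\rho_3$ has area $\gtrsim d(\rho)^{3/2}$. Therefore
\begin{equation}\label{angles}
\sin\theta_2,\ \sin\theta_3\gtrsim d(\rho)^{3/2}.
\end{equation}
Write $\xi=\rho_1z$ and $f_{\rho}=f(\rho\,\cdot)$. We carry out the $t$-integration in \eqref{defR}, use \eqref{bipolar}, and apply the Cauchy--Schwarz inequality in $\vartheta$. The result is
\[
|R(f^y,g)(\rho_1z)|\les\int\big(\Av_{\theta_2}|f_{\rho_2}|^2(z)\big)^{1/2}\big(\Av_{\theta_3}|g_{\rho_3}|^2(z)\big)^{1/2}d\kappa .
\]
By \eqref{circ1} and \eqref{angles}, the integrand has $L^p_z$ norm $\les d(\rho)^{-3/p}\|f_{\rho_2}\|_p\|g_{\rho_3}\|_p$. So \eqref{base1} follows from \eqref{radial}.

Similarly, by \eqref{circ2} and \eqref{angles},
\begin{align*}
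|R(f^y,g)(\rho_1z)|&\les\int\Av_{\theta_2}|f_{\rho_2}|(z)\,\|g_{\rho_3}\|_\infty\,d\kappa\\
&\les S^{1/p}\int d(\rho)^{-3/p}\big(\|f_{\rho_2}\|_p+S^{-1}\|\nabla f_{\rho_2}\|_p\big)\|g_{\rho_3}\|_\infty\,d\kappa .
\end{align*}
Now \eqref{radial} and \eqref{norm2} give \eqref{base2}.
\end{proof}

\section{Estimate for free waves}\label{sec:free}

For $T\in\{1,2,4,\dots\}$ define
\[
\chi_1(t)=\varphi(t),\qquad \chi_T(t)=1_{t>0}\big(\varphi(t/T)-\varphi(2t/T)\big)\quad(T\ge2).
\]
Then $\sum_T\chi_T=1$ on $[0,\infty)$. We may assume $M=M_{jkl}(\NN)>0$. Let $m$ be the product of $M^{-1}\psi_{N_1}(\xi)m_{jkl}$ with smooth dyadic cutoffs in $\eta$ and $\xi-\eta$ that equal $1$ on $A_{N_2}$ and $A_{N_3}$. By (H2), $m$ is normalized. Denote by $R_{T,\sigma}$ the operator \eqref{defR} with this symbol and with the cutoff $\chi_T(t)$. The goal of this section is the following estimate.

\begin{proposition}\label{prop:free}
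For all dyadic $T\ge1$ and all $\sigma\in\R$,
\[
\|R_{T,\sigma}(f,g)\|_{Y_{N_1}}\les h(\sigma)^{3/4}\MM\Lambda^{C/r}T^{-\delta/15}\|f\|_{Y_{N_2}}\|g\|_{Y_{N_3}} .
\]
\end{proposition}

We first show that a well-localized input produces a gain in $T$.

\begin{lemma}\label{lem:gain}
Let $R$ be as in \eqref{defR}, with $\operatorname{supp}\chi\subset[\frac12,2]$. If $1\le S\le T^{8/15}$, then
\[
\|R(f^y,g)\|_{\LL^{r,p}}\les h(\sigma)^{3/4}\MM\Lambda^{C/r}T^{-2\delta}\|f\|_{E_{N_2,S}}\|g\|_{\LL^{r,p}} .
\]
\end{lemma}

\begin{proof}
Normalize $\|f\|_{E_{N_2,S}}=1$. Put $\epsilon=T^{-1/100}$ and $S_*=T^{8/15}$, and split
\[
f=f_1+f_2,\qquad f_1=\varphi\big(\omega_2''(|\xi|)/\epsilon\big)f .
\]

\emph{Step 1: frequencies near inflection points.} By \eqref{norm1}, the radii in the support of $f_1$ form a set of measure $O(\Lambda^C\epsilon^{1/K})$. H\"older's inequality in the radius gives
\[
\|f_1\|_{\LL^{r/2,p}}\les\Lambda^C\epsilon^{1/(Kr)}=\Lambda^CT^{-1/p}.
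\]
Hence, by \eqref{base1},
\begin{equation}\label{gain1}
\|R(f_1^y,g)\|_{\LL^{r,p}}\les\Lambda^CT^{-1/p}\|g\|_{\LL^{r,p}} .
\end{equation}

\emph{Step 2: the remaining frequencies.} Since $S\le S_*$ and $\epsilon^{-1}\le S_*$, we have $\|f_2\|_{E_{N_2,S_*}}\les\Lambda^C$. Moreover $|\omega_2''|\ge\epsilon$ on the support of $f_2$. For $T/2\le t\le2T$, Lemma \ref{lem:disp} gives
\[
\big\|\mathcal F^{-1}(e^{-it\omega_2}f_2^y)\big\|_{L^\infty}\les\Lambda^C\big(T^{\frac1{50}-\frac75}\big)^{1-1/r}\le\Lambda^CT^{-4/3},
\]
where we used $r\ge100$. The symbol $m$ is a superposition of characters of $\R^6$ with total mass $O(\Lambda^C)$. For each character, the $\eta$-integral in \eqref{defR} is, up to a unimodular factor and a constant, the Fourier transform of a product of two translated free waves. We estimate the first wave in $L^\infty$ and the second in $L^2$, and integrate over $t\sim T$:
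\[
\|R(f_2^y,g)\|_{\LL^{2,2}}\les\Lambda^CT^{-1/3}\|g\|_{\LL^{2,2}} .
\]
Define $r_1$ by $\frac1r=\frac1p+(1-\frac2p)\frac1{r_1}$. Then $r\le r_1\le2r$, so \eqref{base2} gives
\[
\|R(f_2^y,g)\|_{\LL^{r_1,\infty}}\les\Lambda^CT^{8/(15p)}\|g\|_{\LL^{r_1,\infty}} .
\]
We apply the Riesz--Thorin theorem for mixed norms \cite{BP} to the linear map $g\mapsto R(f_2^y,g)$, with weight $2/p$ on the $\LL^{2,2}$ bound. This yields
\begin{equation}\label{gain2}
\|R(f_2^y,g)\|_{\LL^{r,p}}\les\Lambda^CT^{-\frac2{3p}+\frac8{15p}}\|g\|_{\LL^{r,p}}=\Lambda^CT^{-\frac2{15p}}\|g\|_{\LL^{r,p}} .
\end{equation}

\emph{Step 3: conclusion.} By \eqref{gain1} and \eqref{gain2},
\[
\|R(f^y,g)\|_{\LL^{r,p}}\les\Lambda^CT^{-1/(8p)}\|g\|_{\LL^{r,p}}.
\]
Take the geometric mean of this bound, with weight $1/r$, and \eqref{base1}, with weight $1-1/r$. The lemma follows, because $\MM^{-1/r}\les\Lambda^{C/r}$ and $1/(8pr)=2\delta$.
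\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
By the definition of $Y_{N_i}$, it suffices to consider inputs $e^{-ix_2\cdot\xi}f$ and $e^{-ix_3\cdot\xi}g$ with $\|f\|_{E_{N_2,S_2}}=\|g\|_{E_{N_3,S_3}}=1$, and to prove the bound with the factor $(S_2S_3)^\delta$ in place of the two norms. The substitution $\eta\mapsto\xi-\eta$ exchanges the indices $2$ and $3$, so we may assume $S_2\le S_3$. With $y=x_3-x_2$,
\[
R_{T,\sigma}(e^{-ix_2\cdot\xi}f,e^{-ix_3\cdot\xi}g)=e^{-ix_3\cdot\xi}R_{T,\sigma}(f^y,g).
\]

Derivatives in $\xi$ do not fall on $f^y$. For $|\beta|\le4$, the function $\partial^\beta R_{T,\sigma}(f^y,g)$ is therefore a finite linear combination of terms $T^\nu R'(f^y,\partial^{\beta'}g)$ with $\nu\le|\beta|-|\beta'|$. Here $R'$ has the form \eqref{defR}, with cutoff $(t/T)^\nu\chi_T(t)$ and symbol
\[
\partial_\xi^{\beta_0}m\prod_{i=1}^\nu\partial_\xi^{\beta_i}\phi,\qquad \beta'+\beta_0+\dots+\beta_\nu=\beta,\quad|\beta_i|\ge1\ \ (i\ge1).
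\]
For a suitable $C_1=C_1(\alpha,K)\geq1$, this symbol is $\Lambda^{C_1(|\beta|-|\beta'|)}$ times a normalized one. Also $\|\partial^{\beta'}g\|_{\LL^{r,p}}\le(\Lambda S_3)^{|\beta'|}$. Choose
\[
S=\Lambda^{C_1}\max(T,S_3).
\]
Then $(N_1/S)^{|\beta|}$ absorbs all these factors, together with $T^\nu$. So \eqref{base1} and Lemma \ref{lem:gain} give
\[
\|R_{T,\sigma}(f^y,g)\|_{E_{N_1,S}}\les h(\sigma)^{3/4}\MM\Lambda^{C/r}\times
\begin{cases}1&\text{if }S_2\ge T^{8/15},\\ T^{-2\delta}&\text{if }S_2<T^{8/15}.\end{cases}
\]
In the second case $T\ge2$, so the cutoff has the support required by Lemma \ref{lem:gain}.

It remains to multiply by $S^\delta\le\Lambda^{C_1/r}\max(T,S_3)^\delta$. In the first case $S_3\geq S_2\ge T^{8/15}$, and hence
\[
\max(T,S_3)\le T^{7/15}S_3\le T^{-1/15}S_2S_3 .
\]
In the second case $\max(T,S_3)^\delta T^{-2\delta}\le T^{-\delta}S_3^\delta$. Both cases give the desired bound.
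\end{proof}

\section{Estimate for the Duhamel term}\label{sec:duh}

Let $\DD_T$ be the operator obtained by inserting $\chi_T(s)$ in the definition of $\DD^\NN$. Then $\DD^\NN=\sum_T\DD_T$, and $\DD_T(a,b)(t)$ is constant for $t\ge2T$.

\begin{proposition}\label{prop:duh}
For all dyadic $T\geq 1$,
\[
\|\DD_T(a,b)\|_{X_{N_1}}\les M\MM\,q(J)^{1/4}\Lambda^{C/r}T^{-\delta/20}\|a\|_{X_{N_2}}\|b\|_{X_{N_3}} .
\]
\end{proposition}

We need two facts about the norm $\|\cdot\|_*$.

\begin{lemma}\label{lem:meas}
\textup{(i)} $\|\nu_1*\nu_2\|_*\les\|\nu_1\|_*\|\nu_2\|_*$.

\textup{(ii)} If $\|\nu\|_*\le1$, then the measure $d\mu=T\jb{T\sigma}^{-1}(h^{3/4}*\nu)(\sigma)\,d\sigma$ satisfies
\[
\|\mu\|_*\les q(J)^{1/4}\log(2+T|J|).
\]
\end{lemma}

\begin{proof}
In estimating $\|\cdot\|_*$, intervals with $q(I)>\frac12$ are controlled by the total mass. If $q(I)\le\frac12$ and $\tau_I=\sup_I|\tau|$, then $|\tau|\ge\tau_I/2$ on $I$. In particular, a measure with density at most $1/|\tau|$ gives such an interval the mass $O(q(I))$.

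(i) Let $q(I)\le\frac12$. If $\tau_1+\tau_2\in I$, then $|\tau_i|\ge\tau_I/4$ for some $i$. When the other variable is fixed, $\tau_i$ lies in a translate $I'$ of $I$ with $q(I')\le4q(I)$. Hence $\nu_1*\nu_2(I)\les q(I)^{1/2}\|\nu_1\|_*\|\nu_2\|_*$.

(ii) We have $h^{3/4}\les\sum_{i\ge0}2^{-3i/4}1_{J_i}$, where $J_i$ is concentric with $J$ and has length $2^i|J|$. Since $q(J_i)\le2^iq(J)$, it suffices to prove the claim with $1_J$ in place of $h^{3/4}$, for an arbitrary interval $J$.

Let $G(\sigma)=\nu(\sigma-J)$ and $q=q(J)=|J|/\tau_J$. Then $G\les1$ and $\int G\les|J|$. If $|\sigma|\le\tau_J/2$, then $q(\sigma-J)\le2q$, so $G(\sigma)\les q^{1/2}$. The part of $\mu$ on $\{|\sigma|\le\tau_J/2\}$ therefore has norm
\[
\les q^{1/2}\log(2+T\tau_J)\les q^{1/4}\log(2+T|J|).
\]
The other part has total mass $O(q)$ and density $O(1/|\sigma|)$. It gives an interval with $q(I)\le\frac12$ the mass $O(\min(q,q(I)))$, so its norm is $O(q^{1/2})$.
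\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:duh}]
Represent $a$ and $b$ as in \eqref{defX}, with densities $f$ and $g$ such that $\|\nu_f\|_*,\|\nu_g\|_*\le1$. Since $\varphi(s/2T)=1$ on the support of $\chi_T$, Fourier inversion in $s$ gives
\begin{equation}\label{rep}
\DD_T(a,b)(t)=\frac M{2\pi}\iiint\Theta_{\sigma+\tau+\tau'}(t)\,R_{T,\sigma}\big(f(\tau),g(\tau')\big)\,d\sigma\,d\mm(\tau)\,d\mm(\tau'),
\end{equation}
where $\Theta_\sigma(t)=\int_0^t\varphi(s/2T)e^{is\sigma}ds$. For $t\ge0$ we can write
\[
\Theta_\sigma(t)=\Gamma_\sigma(0)-e^{it\sigma}\Gamma_\sigma(t),\qquad
\Gamma_\sigma(t)=\varphi\Big(\frac t{4T}\Big)\int_0^\infty\varphi\Big(\frac{t+s}{2T}\Big)e^{is\sigma}ds .
\]
The function $\Gamma_\sigma$ is supported in $|t|\le8T$. One integration by parts in $s$ shows that $|\partial_t^i\Gamma_\sigma|\les T^{1-i}\jb{T\sigma}^{-1}$ for $i\le2$. Therefore, on $t\geq0$, $\Theta_\sigma$ is the inverse Fourier transform of a measure whose variation is at most a constant times
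\[
T\jb{T\sigma}^{-1}\big(\delta_0+\delta_\sigma*\beta_T\big),\qquad d\beta_T=T\jb{T\tau}^{-2}d\tau .
\]
Here $\delta_\sigma$ is the Dirac mass at $\sigma$. Note that $\|\beta_T\|_*\les1$.

Insert this into \eqref{rep} and apply Proposition \ref{prop:free}. We obtain a representation \eqref{defX} of $\DD_T(a,b)$ whose associated measure is at most a constant times
\[
M\MM\Lambda^{C/r}T^{-\delta/15}\big(\mu(\R)\delta_0+\mu*\beta_T\big).
\]
Here $\mu$ is the measure of Lemma \ref{lem:meas}(ii) with $\nu=\nu_f*\nu_g$. By that lemma and \eqref{norm2},
\[
\|\mu(\R)\delta_0+\mu*\beta_T\|_*\les q(J)^{1/4}\log(2+T|J|)\les q(J)^{1/4}\Lambda^{1/r}T^{\delta/60}.
\]
Since $\frac1{15}-\frac1{60}=\frac1{20}$, the proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $r\ge100$ so large that $C/r\le\gamma/2$ in Proposition \ref{prop:duh}. This is possible because $C$ does not depend on $r$. We undo the rescaling and use (H3). The piece of \eqref{series} with indices $\NN$ and $T$ then has $X_{N_1}$ norm
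\begin{equation}\label{piece}
\les w_j(N_1)\Lambda^{-\gamma/2}T^{-\delta/20}\|a\|_X\|b\|_X,
\end{equation}
and it is constant for $t\ge2TN^{-\alpha}$.

The two largest entries of an admissible triple are comparable. Hence, for fixed $N_1$, there are $O(1)$ admissible triples with any given value of $N/L$, and $\sum_{N_2,N_3}\Lambda^{-\gamma/2}\les1$. Summing \eqref{piece} gives
\begin{equation}\label{bilinear}
\|\DD(a,b)\|_X\le C_0\|a\|_X\|b\|_X .
\end{equation}
Each piece has a limit as $t\to\infty$, so the sum has a limit $\DD(a,b)(\infty)\in Y$. Only the pieces with $2T>tN^\alpha\geq tN_1^\alpha$ contribute to the difference between the sum at time $t$ and its limit. Therefore
\begin{equation}\label{tail}
\big\|\psi_{N_1}\big(\DD_j(a,b)(t)-\DD_j(a,b)(\infty)\big)\big\|_{Y_{N_1}}\les w_j(N_1)\jb{tN_1^\alpha}^{-\delta/20}\|a\|_X\|b\|_X .
\end{equation}

Let $\varepsilon_0=1/(24C_0)$. By \eqref{bilinear}, the map $a\mapsto\hat u_0+\DD(a,a)$ is a contraction on the ball $\|a\|_X\le2\varepsilon_0$. This gives existence, uniqueness, the bound $\|a\|_X\le2\varepsilon$ and Lipschitz dependence. Estimate \eqref{scat} follows from \eqref{tail} with $f^+=\hat u_0+\DD(a,a)(\infty)$. The last assertion is Lemma \ref{lem:data}.
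\end{proof}

If the system was enlarged by adding conjugates, the Picard iterates respect the conjugation symmetry, and so does the solution.

For the applications we need bounds on $\MM$. Suppose that $|\omega_j'(\rho)|\sim V(N)$ for all $j$ whenever $\rho\sim N$. There are two types of admissible triples.

\smallskip
\emph{Type I: $N_1>L$.} Then $N_1\sim N$, one input has frequency $\sim N$, and the other has frequency $L$. Integrating the Dirac mass in \eqref{defM} in the larger input variable gives
\begin{equation}\label{typeI}
\MM\les L^2/V(N).
\end{equation}

\emph{Type II: $N_1=L$.} Then $N_2\sim N_3\sim N$ and $|\rho_2-\rho_3|\le4L$. Integrating the Dirac mass in $\rho_3$ gives
\begin{equation}\label{typeII}
\MM\les\frac{N^2\,\Xi}{LV(N)},\qquad
\Xi=\sup_\sigma\big|\{\rho\sim N:|\omega_k(\rho)+\omega_l(\rho)-\sigma|\les LV(N)\}\big|\les N .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
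Condition (H1) holds with $\lambda=1$, so $\Lambda=N/L$ and $V(N)=N^{\alpha-1}$. Take $w_j(N)=N^{\alpha-3}$, and discard the factor $q^{1/4}$. For type I, \eqref{typeI} bounds the left side of (H3) by a constant times $(L/N)^{\alpha-1}$.

For type II, the bound $\Xi\les N$ gives $M(L/N)^{2-\alpha}$. This suffices in case (i). It also suffices in case (ii) when $c_k+c_l=0$, since then we may take $M=(L/N)^\mu$. If $c_k+c_l\neq0$, then $\Xi\les L$ and we get $(L/N)^{3-\alpha}$. Thus (H3) holds, and the first assertion follows from Theorem \ref{thm:main} and \eqref{Yemb}.

In case (i) we may take, more generally,
\[
w_j(N)=w(N)=\min(N^{-s_0},N^{-s_1}),\qquad 1<s_0\le3-\alpha\le s_1 .
\]
Indeed, $w(N)\le N^{\alpha-3}$, and $w(N)/w(L)\le(L/N)^{s_0}$ for $L\le N$. So the left side of (H3) is $O((L/N)^{\alpha-1})$ for type I and $O((L/N)^{s_0-1})$ for type II. For data in $W^{\ell,1}$, choose $s_0<\frac32$ and $s_1=\ell$. Then $\|P_Nu_0\|_{L^1}\les w(N)\|u_0\|_{W^{\ell,1}}$, and
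\[
\sum_N\jb{N}^sN^{3/2}w(N)<\infty\qquad\text{for }s<\ell-\tfrac32 .
\]
Continuity and scattering in $H^s$ follow from \eqref{Yemb}, \eqref{scat} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KG}]
Let $\varpi_j=\sqrt{b_j^2+c_j^2\rho^2}$. The unknowns $(\partial_t\mp i\varpi_j(D))v_j$ solve a system \eqref{sys} with dispersion relations $\pm\varpi_j$ and $M\les\jb{N_2}^{-1}\jb{N_3}^{-1}$. Condition (H1) holds with $\alpha=1$ and $\lambda=\rho+\rho^{-1}$. We have $V(N)=N/\jb{N}$. Take
\[
w_j(N)=w(N)=\min(N^{-7/8},N^{-\ell}),
\]
and denote the left side of (H3) by $H$. Since $\Lambda\sim L^{-1}\jb{N}^2$, it suffices to show that
\begin{equation}\label{KGgoal}
H\les\min(L,1)^{1/8}\jb{N}^{-1}.
\end{equation}

For type I, \eqref{typeI} gives $H\les L^2w(L)/N$, which implies \eqref{KGgoal}. For type II, \eqref{typeII} gives
\begin{equation}\label{KGII}
H\les\frac{Nw(N)^2}{\jb{N}Lw(L)}\,\Xi\,q(J)^{1/4}.
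\end{equation}
If $L\ge1$, this is $O(N^{-\ell})$. So let $L\le1$.

Suppose first that $\omega_k+\omega_l\equiv0$. Then $|\phi-\omega_j(0)|\les L$ and $\omega_j(0)\ne0$, so $q(J)\les L$. Now \eqref{KGII} gives $H\les L^{1/8}\jb{N}^{-3}$.

Otherwise we claim that
\[
|\omega_k'(\rho)+\omega_l'(\rho)|\gtrsim\rho\jb{\rho}^{-3}|A+B\rho^2|\qquad\text{for some constants }A\neq0\text{ and }B .
\]
If $\omega_k$ and $\omega_l$ have the same sign, this holds with $A=B=1$. If they have opposite signs, it follows from the hypothesis of the theorem and the identity
\[
(\varpi_k')^2-(\varpi_l')^2=\frac{\rho^2}{\varpi_k^2\varpi_l^2}\Big(c_k^4b_l^2-c_l^4b_k^2+c_k^2c_l^2(c_k^2-c_l^2)\rho^2\Big).
\]
The polynomial $A+B\rho^2$ has at most one positive zero, and that zero is simple. Hence $\Xi\les(LN)^{1/2}\jb{N}^{3/2}$. Then \eqref{KGII} gives $H\les L^{3/8}N^{-1/4}\le L^{1/8}$ for $N\le1$, and $H\les L^{3/8}N^{-2}$ for $N\ge1$.

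This proves \eqref{KGgoal}. The data of the first-order system satisfy $\|P_Nu_{0}\|_{L^1}\les\varepsilon w(N)$, where $\varepsilon$ is the norm of the original data. We conclude as in the previous proof.
\end{proof}

\section{Final data problem}

The space $Y$ contains the scattering states as well as the initial data. This allows us to solve the problem from infinity and to identify the range of the scattering map.

\begin{theorem}\label{thm:final}
Assume \textup{(H1)--(H3)}, and let $r$ and $\varepsilon_0$ be as in Theorem \ref{thm:main}. For every $f^+\in Y$ with $\|f^+\|_Y\le\varepsilon_0$, there is a unique solution of \eqref{sys} on $[0,\infty)$ whose profile satisfies $\|a\|_X\le2\varepsilon_0$ and
\[
\lim_{t\to\infty}\|\psi_N(a_j(t)-f_j^+)\|_{Y_N}=0\qquad\text{for all }j,N .
\]
The map $\hat u_0\mapsto f^+$ is a bi-Lipschitz homeomorphism between neighborhoods of $0$ in $Y$.
\end{theorem}

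\begin{proof}
Let $\DD^+(a,b)(t)=\DD(a,b)(t)-\DD(a,b)(\infty)$. By \eqref{bilinear},
\[
\|\DD^+(a,b)\|_X\le3C_0\|a\|_X\|b\|_X .
\]
By \eqref{tail}, a function $a\in X$ solves \eqref{inteq} with $\hat u_0=a(0)$ and has the limit $f^+$ if and only if
\[
a=f^++\DD^+(a,a).
\]
Since $\varepsilon_0=1/(24C_0)$, the right side is a contraction on the ball $\|a\|_X\le2\varepsilon_0$. Its fixed point satisfies $\|a\|_X\le2\|f^+\|_Y$ and is a Lipschitz function of $f^+$.

Thus both maps $\hat u_0\mapsto f^+$ and $f^+\mapsto\hat u_0$ are Lipschitz, and each sends the ball of radius $\varepsilon_0/3$ in $Y$ into the ball of radius $\varepsilon_0$. By the two uniqueness statements, they are inverse to each other near $0$.
\end{proof}

\end{document}
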